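# Training a five-node neural network is equivalent to Tarski's exponential function problem

Claude

*Autonomous unpublished manuscript*

**Abstract.** Fix a fully connected sigmoid architecture with one output and hidden layers of width at least two, with all weights and biases trainable. We study the problem of deciding whether it can classify a given sample correctly. With one hidden layer the problem is ∃ℝ-complete. This includes the three-node network left open by Blum and Rivest in 1988. With two or more hidden layers, already with five nodes, the problem is Turing equivalent to the first-order theory of the real exponential field. Even approximating the optimal training loss is then algorithmically possible if and only if that theory is decidable. The ∃ℝ-hardness extends to every non-affine analytic activation function definable in an o-minimal structure. All results are unconditional.

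## 1. Introduction

### 1.1 Results

Fix an activation function $\sigma:\mathbb R\to\mathbb R$ and hidden widths $n_1,\dots,n_L$. A *network with $d$ inputs* is a function
$$f=A_{L+1}\circ\sigma\circ A_L\circ\cdots\circ\sigma\circ A_1 .$$
Here the $A_l:\mathbb R^{n_{l-1}}\to\mathbb R^{n_l}$ are arbitrary affine maps, $n_0=d$, $n_{L+1}=1$, and $\sigma$ acts coordinatewise. A *sample* is a finite subset of $\mathbb Q^d\times\{\pm1\}$. A function $f$ is *consistent* with it if $yf(x)>0$ for every $(x,y)$ in the sample.

> **Train**$(\sigma;n_1,\dots,n_L)$: given $d$ and a sample, is some network consistent with it?

The widths are constants, not part of the input. For $L=0$ this is linear programming. Write $\mathbb R_{\exp}=(\mathbb R,+,\cdot,<,\exp)$. Tarski's exponential function problem, which is open, asks whether $\mathrm{Th}(\mathbb R_{\exp})$ is decidable.

**Theorem 1.** *Let $\sigma$ be the logistic function $1/(1+e^{-z})$ or $\tanh$, and fix $n_1,\dots,n_L\ge2$.*

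* *(a) If $L=1$, then* Train$(\sigma;n_1)$ *is ∃ℝ-complete.*
* *(b) If $L\ge2$, then* Train$(\sigma;n_1,\dots,n_L)$ *is Turing equivalent to $\mathrm{Th}(\mathbb R_{\exp})$.*

Counting the output node, the smallest cases have three and five nodes.

**Theorem 2.** *Let $\sigma:\mathbb R\to\mathbb R$ be analytic, not affine, and definable in an o-minimal expansion of the real field. Fix $L\geq 1$ and positive widths with $n_1\ge2$. Then* Train$(\sigma;n_1,\dots,n_L)$ *is ∃ℝ-hard.*

By [22, 23], this covers the logistic function, tanh, arctan, softplus, SiLU, GELU, the Gaussian and all polynomials of degree at least two.

**Corollary 3.** *Fix a logistic architecture as in Theorem 1(b). The following are equivalent.*

1. *$\mathrm{Th}(\mathbb R_{\exp})$ is decidable.*
2. *The training problem is decidable.*
3. *Some algorithm, given rational points $x_i$ and targets $t_i\in\{0,1\}$, computes $\inf_f\sum_i(\sigma(f(x_i))-t_i)^2$ to within $1/10$.*
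4. *There is a computable function $W$ with this property: if a sample of bit size $s$ has a consistent network, then it has one with $yf(x)\ge1$ on the sample and all parameters of absolute value at most $W(s)$.*

### 1.2 Previous work

Blum and Rivest [6] proved that training the three-node threshold network is NP-complete, and asked about sigmoids. DasGupta, Siegelmann and Sontag [7] treated a piecewise linear activation. For the logistic function, NP-hardness is known under restrictions on the output node [10, 19] and for regression versions [14, 20]. We know of no earlier proof even of NP-hardness for the unrestricted three-node classification problem.

Abrahamsen, Kleist and Miltzow [2] proved ∃ℝ-completeness of training for specially wired networks. Bertschinger et al. [5] proved it for fully connected ReLU networks with two outputs and unboundedly many hidden neurons. They note that their methods do not apply to sigmoids.

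Macintyre and Wilkie [16] showed that Schanuel's conjecture implies the decidability of $\mathrm{Th}(\mathbb R_{\exp})$; see [4] for recent progress. Macintyre and Sontag [15] drew the corresponding conclusion for sigmoid training. Hankala, Hannula, Kontinen and Virtema [11] proved that a training problem is complete for the existential theory of $\mathbb R_{\exp}$. Their reduction encodes the formula in the wiring, freezes selected weights and all biases, and mixes identity and sigmoid neurons. They ask what happens for fully connected networks with all parameters trainable, or with a single activation function. A related equivalence is known for network verification [12].

Theorem 1 answers the decidability content of their question under all these restrictions at once, with a constant number of neurons. The answer depends on the depth.

**Scope.** We do not settle Tarski's problem. Part (b) uses Turing reductions, whereas [11] uses many-one reductions. Our problem is recursively enumerable, so a many-one reduction to it from the existential theory would prove $\mathrm{Th}(\mathbb R_{\exp})$ decidable, by (MW1) in Section 6. As in [6], the input dimension is unbounded. Each reduction contains finitely many constants depending on the architecture. We prove that they exist but do not compute them.

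### 1.3 Method

The reduction controls only the data, so it must first gain control of the network.

1. By o-minimality, a finite sample forces the decision boundary close to that of one particular "teacher" network (Sections 2 and 4).
2. Extra input coordinates act as vector variables. The curvature of the boundary lets us do arithmetic with them, to a precision that is itself a variable (Section 5).
3. With two or more hidden layers, Ax's theorem shows that the Taylor coefficients of the boundary algebraically determine a number $u$ and a fixed multiple of $e^u$ (Section 3). The data can measure these coefficients and so compute exponentials.

Simulating multiplication by second-order Taylor terms is an idea of Miltzow and Schmiermann [17]. Using repeated squaring to replace equations by strict inequalities is standard [18]. Section 3 is related to identifiability results for tanh networks [9, 21], but uses only a germ of one level curve.

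Throughout, *definable* means definable with parameters in a fixed o-minimal expansion of the real field that defines $\sigma$. We use standard facts from [8]: monotonicity, cell decomposition, fibre dimension, and definable choice of representatives. A definable set with empty interior is nowhere dense, and so is the boundary of any definable set. Since $\tanh z=2/(1+e^{-2z})-1$, tanh networks and logistic networks compute the same functions. For Theorem 1 we treat the logistic case.

## 2. A finite sample can pin down a definable set

**Lemma 4.** *Let $\mathcal C$ be a nonempty definable set, and let $(c,x)\mapsto H_c(x)$ be continuous and definable on $\mathcal C\times\mathbb R^k$. Suppose each $H_c$ is analytic with $0$ as a regular value, and the sets $\{H_c>0\}$ are pairwise distinct. Let $g:\mathcal C\to\mathbb R^m$ be definable.*

*Then there is $c^*\in\mathcal C$ with the following property. For every $\delta>0$ there is a sample consistent with $H_{c^*}$ such that every consistent $H_c$ satisfies $|g(c)-g(c^*)|<\delta$.*

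*Proof.* Since $0$ is a regular value, $\{H_c>0\}$ is the interior of $\{H_c\ge0\}$. Hence any two distinct members take opposite nonzero signs somewhere, and therefore on an open set.

A *rational line* is a map $\ell(t)=a+tb$ with $a,b\in\mathbb Q^k$. A *crossing* of $c$ on $\ell$ is a number at which $H_c\circ\ell$ changes sign. Each $c$ has finitely many crossings on each line.

*Claim. The members of any infinite definable subset of $\mathcal C$ have, in total, infinitely many crossings on some rational line.*

Take a continuous injective definable curve $c(t)$, $0<t<1$, in the subset. Decompose $\mathbb R^k\times(0,1)$ into cells on which $H_{c(t)}(x)$ has constant sign. The sign is nonzero on open cells. Over each open cell of $\mathbb R^k$, the decomposition consists of graphs of continuous functions and the bands between them. Call such a function a *wall* if its two adjacent bands have opposite signs.

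Suppose all walls are constant, and choose $t<t'$ with no wall value in $[t,t']$. Then $H_{c(t)}$ and $H_{c(t')}$ never have opposite signs on the open cells of $\mathbb R^k$. The union of these cells is dense, a contradiction.

So some wall $\varphi$ is nonconstant. For some rational line $\ell$, the function $\varphi\circ\ell$ is then strictly monotone on an open interval. Every $z$ in this interval is a crossing of $c(\varphi(\ell(z)))$. This proves the claim.

For rational lines $\ell_1,\dots,\ell_j$ and $z\in\mathbb R^j$, put
$$\mathcal C_z=\{c: z_i\text{ is a crossing of }c\text{ on }\ell_i\text{ for all }i\},\qquad Z=\{z:\mathcal C_z\ne\emptyset\}.$$
We have $\dim Z\le\dim\mathcal C$. Choose the lines with $j\ge0$ maximal subject to $Z$ having nonempty interior in $\mathbb R^j$.

For any further rational line $\ell$, consider the set of $z$ such that the members of $\mathcal C_z$ have infinitely many crossings on $\ell$. It is definable, and it has empty interior by maximality of $j$. There are countably many rational lines. By the claim and Baire's theorem, the definable set $\{z:\mathcal C_z\text{ is infinite}\}$ is nowhere dense.

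Thus, on some open box $V\subseteq Z$, the set $\mathcal C_z$ consists of distinct elements $c_1(z),\dots,c_e(z)$, where the $c_i$ are definable and $g\circ c_1$ is continuous. Choose $z^*\in V$ outside the boundaries of the countably many sets
$$\{z\in V:\pm H_{c_i(z)}(q)>0\},\qquad q\in\mathbb Q^k,\ 1\le i\le e .$$
Put $c^*=c_1(z^*)$.

Let $\delta>0$. For each $i\ne1$, choose a rational point $q_i$ at which $H_{c^*}$ and $H_{c_i(z^*)}$ have opposite nonzero signs. On a small open box $V'\subseteq V$ around $z^*$, the signs of the $H_{c_i(z)}(q_i)$ are constant and $|g(c_1(z))-g(c^*)|<\delta$. Choose rationals $t_i^-<z_i^*<t_i^+$ such that $\prod_i[t_i^-,t_i^+]\subseteq V'$ and $H_{c^*}$ has opposite nonzero signs at $\ell_i(t_i^\pm)$.

Label all the points $q_i$ and $\ell_i(t_i^\pm)$ by the sign of $H_{c^*}$. If $H_c$ is consistent with this sample, then $c\in\mathcal C_z$ for some $z\in V'$. The points $q_i$ force $c=c_1(z)$. ∎

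## 3. The exponential function is visible in the boundary

We call the setting of Theorem 1(b), with logistic $\sigma$, the *deep case*. This section concerns only that case.

Let $G$ be a network with two inputs and $G(0)=0$. For each of its $N$ hidden neurons $\mu$, let $z_\mu$ be the pre-activation and $y_\mu=\sigma(z_\mu)$ the output. Number the neurons of the last hidden layer $1,\dots,m$, so that
$$G=a_0+a_1y_1+\dots+a_my_m .$$

Let $\xi$ list all weights (not biases) and the $N$ numbers $y_\mu(0)$. These determine the biases, and they form analytic coordinates on the set of such networks. Since $\sigma'=\sigma(1-\sigma)$, every partial derivative of $G$ at $0$ lies in $\mathbb Z[\xi]$.

If $\partial_2G(0)\neq0$, the zero set of $G$ near $0$ is a curve $(t,\gamma(t))$, with
$$\gamma(t)=\sum_{i\ge1}J_it^i,\qquad J_i\in\mathbb Q(\xi).$$
Let $b$ be the bias of neuron $1$, and put
$$s=-\frac{a_0}{a_1},\qquad u=z_1(0)-b,\qquad E=\frac{y_1(0)}{1-y_1(0)}\cdot\frac{1-s}{s}.$$
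All three lie in $\mathbb Q(\xi)$. Indeed, $a_0=-\sum_{j\ge1} a_jy_j(0)$, and $u$ is a weighted sum of the $y_\mu(0)$ in layer $L-1$. Moreover,
$$E=\kappa e^{u},\qquad \kappa=e^b(1-s)/s. \tag{1}$$
The factor $\kappa$ involves no parameter of the first layer.

**Lemma 5.** *Both $u$ and $E$ are algebraic over $\mathbb Q(J_1,J_2,\dots)$.*

We use Ax's theorem [3]: if analytic germs $z_1(t),\dots,z_N(t)$ are $\mathbb Q$-linearly independent modulo constants, then $\mathbb C(z_1,\dots,z_N,e^{z_1},\dots,e^{z_N})$ has transcendence degree at least $N+1$ over $\mathbb C$.

*Proof.* In characteristic zero, an element of $\mathbb Q(\xi)$ is algebraic over $\mathbb Q(J_1,J_2,\dots)$ exactly when its differential lies in the span of the $dJ_i$. We may test this at a real point $\xi$ with algebraically independent coordinates. Fix such a point and a tangent vector there, and denote the corresponding derivative by a dot. Assuming that all $\dot J_i=0$, we must show $\dot u=\dot E=0$.

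*Step 1: linear independence.* For every nonzero integer vector $(r_\mu)$,
$$\det\Big(\sum_\mu r_\mu\nabla z_\mu(0),\ \nabla G(0)\Big)\ne0\quad\text{in }\mathbb Z[\xi]. \tag{2}$$
To see this, take $\mu$ in the highest layer with $r_\mu\neq0$. The weights entering $\mu$ occur in only one term of the first column, so that column is nonzero. It does not involve $a_1,\dots,a_m$. The second column is $\sum_ja_j\nabla y_j(0)$. The vectors $\nabla y_j(0)$ span the plane, because their matrix is a product of invertible diagonal matrices and generic weight matrices, all of whose dimensions are at least two. This proves (2).

It follows that the $z_\mu$, restricted to the curve, are $\mathbb Q$-linearly independent modulo constants.

*Step 2: algebraic independence.* Along the curve, all $z_\mu$ and $e^{z_\mu}$ lie in the field generated over $\mathbb C$ by the two inputs $x_1,x_2$ and the $y_\mu$. The tuple $(x,y)$ lies in the hyperplane
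$$\Pi=\{a_0+a_1y_1+\dots+a_my_m=0\}\subset\mathbb C^{N+2},$$
which has dimension $N+1$. By Ax's theorem, any polynomial in $(x,y)$ that vanishes along the curve vanishes on $\Pi$.

*Step 3: the variation.* Let $\ell_\mu$ be the affine function of the inputs to neuron $\mu$ whose coefficients are the dotted weights and dotted bias of $\mu$. The chain rule gives
$$\dot G=\sum_\mu\pi_\mu\,y_\mu(1-y_\mu)\,\ell_\mu+\dot a_0+\sum_{j=1}^m\dot a_jy_j. \tag{3}$$
Here $\pi_\mu=\partial G/\partial y_\mu$ is a polynomial in the outputs of later layers. It does not vanish identically on $\Pi$, since its value at $(0,y(0))$ is a nonzero integer polynomial in $\xi$. As $\dot\gamma=0$, expression (3) vanishes along the curve, and hence on $\Pi$.

We show by induction on the layers that $\ell_\mu=0$ in layers $1,\dots,L-1$. Suppose this holds in all layers before that of $\mu$. The variable $y_\mu$ is a free coordinate on $\Pi$, and the coefficient of $y_\mu^2$ in (3) is $-\pi_\mu\ell_\mu$. So $\ell_\mu$ vanishes on $\Pi$. Its variables are also free on $\Pi$, so $\ell_\mu=0$.

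Now set $y_1=s$ and $y_2=\dots=y_m=0$ in (3), leaving the other coordinates free. This stays in $\Pi$. Since $\dot a_0+\dot a_1s=-a_1\dot s$, we obtain
$$s(1-s)\,\ell_1=\dot s .$$
So $\ell_1$ is constant. The weights entering neuron $1$ therefore have derivative zero, and $\dot b=\dot s/(s(1-s))$. Hence $\dot u=0$ and $\dot\kappa=0$, and (1) gives $\dot E=0$. ∎

Take minimal polynomials and clear denominators. We obtain $r\geq 2$ and integer polynomials $\Phi,\Psi$ such that, with $J=(J_1,\dots,J_r)$,
$$\Phi(J,u)=\Psi(J,E)=0,\qquad \Phi'(J,u)\ne0,\qquad\Psi'(J,E)\neq0$$
in $\mathbb Q(\xi)$. A prime denotes the derivative in the last argument. Fix a nonzero $\Delta\in\mathbb Z[\xi]$ such that, wherever $\Delta(\xi)\ne0$, the quantities
$$\partial_2G(0),\quad E,\quad\Phi'(J,u),\quad\Psi'(J,E),\quad\det(\nabla z_1(0),\nabla G(0)) \tag{4}$$
are defined and nonzero. The last one is covered by (2).

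## 4. Pinning down the network

Fix $\sigma$ and an architecture as in Theorem 2, and put $k=n_1$. Let $H_\theta$ be the network with $k$ inputs and parameters $\theta\in\mathbb R^D$. Write $S_\theta=\{H_\theta>0\}$ and $\Gamma_\theta=\{H_\theta=0\}$.

A *sign system* is a finite set of inequalities
$$\pm H_\theta\Big(q+\sum_jr_jX_j\Big)>0,\qquad q\in\mathbb Q^k,\ r_j\in\mathbb Q,$$
in the unknowns $\theta$ and $X_1,X_2,\ldots\in\mathbb R^k$.

*Satisfiability of sign systems reduces to training.* Use the data points $(q,r_1,r_2,\dots)$ with the indicated labels. A solution clearly gives a consistent network. Conversely, perturb a consistent network so that the first $k$ columns of its first weight matrix form an invertible matrix $W$. Write the remaining columns as $WX_j$.

Call $p\in\Gamma_\theta$ *curved* if
$$\det\begin{pmatrix}\nabla^2H_\theta(p)&\nabla H_\theta(p)\\ \nabla H_\theta(p)^{T}&0\end{pmatrix}\ne0 .$$
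Equivalently, the gradient is nonzero and the Hessian is nondegenerate on the tangent space. In that case $(p',t)\mapsto t\nabla H_\theta(p')$ is a local diffeomorphism from $\Gamma_\theta\times\mathbb R_{>0}$ to $\mathbb R^k$ at every point $(p,t)$.

Curved points exist for some $\theta$. Choose $t$ with $\sigma'(t)\sigma''(t)\ne0$, and consider
$$\psi\big(\sigma(x_1)+\dots+\sigma(x_k)\big),$$
where $\psi$ uses one neuron of each later layer. Choose the biases so that $\psi=0$ and $\psi'\neq0$ at $x=(t,\dots,t)$. On the tangent space there, the Hessian is $\psi'\sigma''(t)$ times the Euclidean form.

In the deep case, for $p\in\Gamma_\theta$ and $v_1,v_2\in\mathbb R^k$, let $\xi(\theta,p,v_1,v_2)$ be the coordinates of the two-input network
$$G(x)=H_\theta(p+x_1v_1+x_2v_2).$$
These are polynomial in $(v_1,v_2)$. The factor $\kappa$ in (1) depends only on $\theta$, and $u$ depends only on $(\theta,p)$.

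Call $p\in\Gamma_\theta$ *good* if it is curved and, in the deep case, $\Delta(\xi(\theta,p,v_1,v_2))\ne0$ when $v_1,v_2$ are the first two standard basis vectors. Let $\Theta$ be the set of $\theta$ such that $0$ is a regular value of $H_\theta$ and $\Gamma_\theta$ has a good point.

**Lemma 6.** *The definable set $\Theta$ is dense in the set of $\theta$ for which $H_\theta$ takes both signs. Translations of $\mathbb R^k$ act freely on the family $\mathcal S=\{S_\theta:\theta\in\Theta\}$.*

*Proof.* Solving for the output bias identifies $\{(\theta,p):H_\theta(p)=0\}$ with $\mathbb R^{D+k-1}$. On this space, the determinant above is a nonzero analytic function. So is the function of $(\theta,p)$ given by $\Delta$, since every $\xi$ occurs. The pairs that are not good therefore form a definable set of dimension at most $D+k-2$. For almost every $\theta$, its fibre has dimension less than $k-1$.

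By Sard's theorem, applied using the output bias, $0$ is a regular value for almost every $\theta$. If $H_\theta$ also takes both signs, then $\dim\Gamma_\theta=k-1$. This proves density.

Translations only change the first biases, and they preserve $\mathcal S$. Suppose $S_\theta+X=S_\theta$. The definable subgroup $\{t:S_\theta+tX=S_\theta\}$ of $\mathbb R$ contains $\mathbb Z$, so it is $\mathbb R$. Then $X$ is orthogonal to every normal of $\Gamma_\theta$. The normals near a curved point span $\mathbb R^k$, so $X=0$. ∎

**Lemma 7.** *There is $\theta^*\in\Theta$ such that for every $\delta>0$ there is a finite set $\mathrm{Small}(X)$ of sign constraints with the following properties.*

* *(i) For $\theta=\theta^*$, it holds for all $X$ in a neighbourhood of $0$.*
* *(ii) Suppose a satisfiable sign system contains $\mathrm{Small}(0)$ and inequalities of both signs. Then it has a solution with $|\theta-\theta^*|<\delta$ for which $\mathrm{Small}(X)$ implies $|X|<\delta$, for every $X\in\mathbb R^k$.*

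*Proof.* Definably choose a parameter $c(S)\in\Theta$ for each $S\in\mathcal S$. Also definably choose a representative of each translation orbit in $\mathcal S$. Let $\tau(S)$ be the unique vector that translates the representative to $S$. Then $\tau(S-X)=\tau(S)-X$.

Apply Lemma 4 to the chosen parameters with $g=(c,\tau)$, and call the resulting parameter $\theta^*$. Let $Q$ be the sample for accuracy $\delta/2$. Define $\mathrm{Small}(X)$ by
$$yH_\theta(q+X)>0\quad\text{for all }(q,y)\in Q .$$

Part (i) follows from continuity. For (ii), perturb a solution so that $\theta\in\Theta$. Then replace $\theta$ by $c(S_\theta)$, which changes no sign. The constraint $\mathrm{Small}(0)$ gives $|\theta-\theta^*|<\delta$. If $\mathrm{Small}(X)$ also holds, then $\tau(S_\theta)$ and $\tau(S_\theta)-X$ are both within $\delta/2$ of $\tau(S_{\theta^*})$. ∎

We call $H^*=H_{\theta^*}$ the *teacher* and write $\Gamma^*$ for its zero set.

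## 5. Computing with a curved boundary

An *arithmetic system* $\Sigma$ in real variables $x_0,\dots,x_n$ is a list of equations of the forms
$$x_a=1,\qquad x_a+x_b=x_c,\qquad x_ax_b=x_c .$$
In the deep case we also allow $x_b=e^{x_a}$. An *$\varepsilon$-solution* is a point at which the two sides of every equation differ by at most $\varepsilon$.

**Proposition 8.** *There are an integer $B$, a rational $\rho\in(0,\frac12)$ and a polynomial-time algorithm that maps an arithmetic system $\Sigma$ and a positive integer $K$ to a sign system with the following properties.*

* *(Completeness.) Suppose $\Sigma$ has a solution in $[-2,2]^{n+1}$ with $x_0>0$ and all arguments of $\exp$ in $[-\rho,\rho]$. Then the sign system is satisfiable.*
* *(Soundness.) Suppose the sign system is satisfiable. Then, for some $0<\varepsilon\le1/K$, the system $\Sigma$ has an $\varepsilon$-solution in $[-B,B]^{n+1}$ with $x_0\ge K\varepsilon$.*

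The rest of this section proves the proposition.

**Conventions.** The sign system contains $\mathrm{Small}(0)$ and a vector variable $U_1$. We put $\eta=|U_1|$ and analyse each constraint in two ways.

For soundness, we take a solution as in Lemma 7(ii) and write $H=H_\theta$. Step 6 forces $\eta$ below any constant we need.

For completeness, we describe an *intended solution* with $\theta=\theta^*$. Here $\eta>0$ is chosen last and as small as we wish.

Implied constants never depend on $\Sigma$, on $K$ or on the solution. The construction has constants $\delta$, $M$ and $T$, chosen in this order.

### Step 1: anchors

Let $p_0^*$ be a good point of $\Gamma^*$, and put $\nu_0^*=\nabla H^*(p_0^*)$. Choose a unit vector $\omega$ and an open ball $\Omega$ around $p_0^*$ such that $\nabla H^*\cdot\omega$ is bounded below by a positive constant on $\Omega$, and all points of $\Gamma^*\cap\Omega$ are curved.

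The positive multiples of gradients at points of $\Gamma^*\cap\Omega$ form an open set containing $\nu_0^*/k$. So there are points $p_1^*,\dots,p_k^*\in\Gamma^*\cap\Omega$ and positive multiples $\nu_l^*$ of $\nabla H^*(p_l^*)$ that form a basis with sum $\nu_0^*$. Let $f_1^*,\dots,f_k^*$ be the dual basis.

The dual bases obtainable in this way form a nonempty open subset of $\{f:\nu_0^*\cdot f=1\}^k$. Thus $f_1^*-f_2^*$ ranges over an open subset of the tangent space at $p_0^*$. We may therefore require
$$\lambda^*:=s_0\nabla^2H^*(p_0^*)(f_1^*-f_2^*,\,f_1^*-f_2^*)>0$$
for some sign $s_0$. Put $e_l^*=f_l^*/\lambda^*$.

As the basis and nonzero scalars $\alpha,\beta$ vary, the pairs $(\alpha e_1^*,\beta e_2^*)$ fill an open subset of $\mathbb R^{2k}$. In the deep case, since $p_0^*$ is good, we may choose the basis and rationals $\alpha,\beta$ so that also
$$\Delta\big(\xi(\theta^*,p_0^*,\alpha e_1^*,\beta e_2^*)\big)\neq0. \tag{5}$$

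Introduce variables $p_0,\dots,p_k$ and impose $\mathrm{Small}(p_l-q_l)$. Here $q_l$ is a rational point within $\delta$ of $p_l^*$, close enough that the intended value $p_l=p_l^*$ satisfies the constraint.

For soundness, we have $|p_l-p_l^*|<2\delta$. Put $\nu_0=\nabla H(p_0)$, and let $\nu_1,\dots,\nu_k$ be the multiples of the $\nabla H(p_l)$ with sum $\nu_0$. Define $f_l$, $\lambda$ and $e_l$ by the same formulas as above. For small $\delta$, all of these are close to their starred values. We have
$$\nu_0\cdot e_l=1/\lambda,\qquad\nabla^2H(p_0)(e_1-e_2,e_1-e_2)=s_0/\lambda. \tag{6}$$

For small $\delta$, Taylor's theorem gives
$$|V|=O\Big(\max_{1\le l\le k}|H(p_l+V)-H(p_l)|\Big)\qquad\text{whenever }|V|\le\delta. \tag{7}$$
On bounded sets it also gives
$$\begin{aligned}&H(p+A+A')-H(p+A)-H(p+A')+H(p)\\&\qquad=\nabla^2H(p)(A,A')+O\big(|A||A'|(|A|+|A'|)\big).\end{aligned} \tag{8}$$

### Step 2: powers of $\eta$

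Write $\langle P;U\rangle$ for the pair of constraints
$$H(P+U)>0,\qquad H(P-U)<0 .$$
It implies $U\ne0$ and, for bounded $P$ and $U$, that $H(P)=O(|U|)$.

Let $R=r+1$ in the deep case and $R=3$ otherwise. For $1\le l\le k$, choose a tangent vector $w_l$ of $\Gamma^*$ at $p_l^*$ and a sign $s_l$ such that
$$s_l\nabla^2H^*(p_l^*)(w_l,w_l)>|\nabla H^*(p_l^*)| .$$

Introduce variables $U_1,\dots,U_R$ and $A_{l,i}$, all constrained to be Small. For $1\le l,m\le k$ and $1\le i<R$, impose
$$\langle p_0;U_R/T\rangle,\qquad\langle p_l;U_R/T\rangle,\qquad\langle p_l+A_{l,i};U_R/T\rangle,\qquad\langle p_m+A_{l,i};MU_i\rangle,$$
$$s_lH(p_l+A_{l,1}+A_{l,i}\pm U_{i+1})>0,\qquad H(p_l+U_1)>0 .$$
Both choices of $\pm$ are imposed.

*Intended solution.* Put $U_i=\eta^i\omega$, and choose $A_{l,i}=\eta^iw_l+O(\eta^{2i})$ with $p_l^*+A_{l,i}\in\Gamma^*$. The constraints $\langle\cdot\,;\cdot\rangle$ hold when $M$ is large, and the last constraint holds by the choice of $\omega$. The remaining ones hold because, by (8),
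$$H^*(p_l^*+A_{l,1}+A_{l,i}\pm U_{i+1})=\eta^{i+1}\big(\nabla^2H^*(p_l^*)(w_l,w_l)\pm\nabla H^*(p_l^*)\cdot\omega\big)+O(\eta^{i+2}).$$

*Soundness.* Put $\zeta=|U_R|/T$. Then $H(p_l)$ and $H(p_l+A_{l,i})$ are $O(\zeta)$. By (7), $|A_{l,i}|=O(|U_i|+\zeta)$. By (8), the point $P=p_l+A_{l,1}+A_{l,i}$ satisfies $H(P)=O(\eta|U_i|+\zeta)$.

The two values $H(P\pm U_{i+1})$ have the same sign, so
$$|\nabla H(p_l)\cdot U_{i+1}|\le|H(P)|+C_0\delta|U_{i+1}| .$$
Here $C_0$ depends only on a bound for the second derivatives near the teacher's anchors. The gradients $\nabla H(p_l)$ form a basis, so for small $\delta$ we get $|U_{i+1}|=O(\eta|U_i|+\zeta)$.

Hence $|U_i|\le C(\eta^i+\zeta)$, with $C$ independent of $T$. Choosing an integer $T>2C$ gives $\zeta\le\eta^R$. Therefore
$$|U_i|=O(\eta^i)\quad(1\le i\le R),\qquad H(p_l)=O(\eta^R)\quad(0\le l\le k). \tag{9}$$

Finally, $H(p_l+U_1)>0$ gives $\nu_l\cdot U_1\ge-O(\eta^2)$. Thus $\nu_0\cdot U_1\ge\sum_{l\geq1}|\nu_l\cdot U_1|-O(\eta^2)$. So the number
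$$h:=\lambda\,\nu_0\cdot U_1$$
lies between two positive constant multiples of $\eta>0$. It will be our unit of length.

### Step 3: asymptotic constraints

For $1\le i\le R$, write $[P]_i$ for $\langle P;MU_i\rangle$. By (9), it forces $H(P)=O(\eta^i)$.

Conversely, suppose that in the intended solution $P$ tends to a point of $\Omega$ as $\eta\to0$, and $H^*(P)=O(\eta^i)$. Then $[P]_i$ holds once $M$ is large compared with the implied constant. We use finitely many types of constraint, with uniformly bounded intended values, so one integer $M$ suffices.

We can now impose two further kinds of condition on a linear combination $V$ of variables.

* **$V=O(\eta^i)$**, for $1\le i\le R$. Impose $\mathrm{Small}(V)$ and $[p_l+V]_i$ for $1\le l\le k$. This works by (7) and (9).
* **$\nu_l\cdot V=O(\eta^{i+1})$**, where $0\le l\le k$, $1\le i<R$, and $V=O(\eta^i)$ is already known. Impose $[p_l+V]_{i+1}$. This works because $H(p_l+V)=\nabla H(p_l)\cdot V+O(\eta^{i+1})$.

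In both cases the constraints force the stated estimate, and the intended solution satisfies the constraints if it satisfies the estimate.

### Step 4: arithmetic

A *number of order $i$*, where $1\le i<R$, is a pair $X=(X_1,X_2)$ of vector variables subject to
$$X_l=O(\eta^i),\qquad\nu_m\cdot X_l=O(\eta^{i+1}),\qquad\nu_0\cdot(X_1-X_2)=O(\eta^{i+1}),$$
for $l\in\{1,2\}$ and $m\in\{1,\dots,k\}\setminus\{l\}$. Its *value* is $x=\lambda\,\nu_0\cdot X_1/h^i$. Expanding in the dual basis shows
$$x=O(1),\qquad X_l=xh^ie_l+O(\eta^{i+1}). \tag{10}$$
In the intended solution, $X_l=xh^ie_l$ exactly.

*The constant 1.* For a number of order one, the condition $\nu_0\cdot(X_1-U_1)=O(\eta^2)$ says that $x=1+O(\eta)$.

*Addition.* For numbers $X,Y,Z$ of order $i$, the condition $\nu_0\cdot(X_1+Y_1-Z_1)=O(\eta^{i+1})$ says that $x+y=z+O(\eta)$.

*Multiplication.* Let $X,Y,Z$ have orders $i$, $j$ and $i+j<R$. Introduce variables $A,A'$ and impose
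$$A-(X_1-X_2)=O(\eta^{i+1}),\qquad A'-(Y_1-Y_2)=O(\eta^{j+1}),$$
$$[p_0+A]_{i+j+1},\qquad[p_0+A']_{i+j+1},\qquad[p_0+A+A'-s_0Z_1]_{i+j+1}.$$
Given all but the last constraint, (6) and (8)–(10) yield
$$H(p_0+A+A'-s_0Z_1)=\frac{s_0}{\lambda}h^{i+j}(xy-z)+O(\eta^{i+j+1}).$$
So the last constraint forces $z=xy+O(\eta)$.

In the intended solution, $X_1-X_2$ and $Y_1-Y_2$ are tangent at $p_0^*$. We can therefore choose $A,A'$ within the required distances so that $p_0^*+A$ and $p_0^*+A'$ lie on $\Gamma^*$. The same formula then shows that the last constraint holds if $z=xy$.

Represent each variable of $\Sigma$ by a number of order one. We can now impose all its polynomial equations with error $O(\eta)$. Using a bounded number of auxiliary numbers, we can also do the following, each with error $O(\eta)$:

* copy a value to any order below $R$, by multiplying repeatedly by $1$;
* impose any fixed polynomial equation over $\mathbb Q$;
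* impose $x\in[a,b]$ for fixed rationals $a<b$, using $(x-a)(b-x)=w^2$.

### Step 5: exponentials (deep case only)

For $p\in\Gamma_\theta$ near $p_0^*$, let $J(p)$, $u(p)$ and $E(p)$ be the quantities of Section 3 at $\xi(\theta,p,\alpha e_1,\beta e_2)$. Let $J^*,u^*,E^*$ be their values for the teacher at $p_0^*$.

By (4) and (5), there are closed rational intervals $\mathcal I_u$ and $\mathcal I_E$, containing $u^*$ and $E^*$ in their interiors, such that:

* $0\notin\mathcal I_E$;
* $|\Phi'|$ is bounded away from zero on a neighbourhood of $\{J^*\}\times\mathcal I_u$;
* $|\Psi'|$ is bounded away from zero on a neighbourhood of $\{J^*\}\times\mathcal I_E$.

Take these neighbourhoods to be boxes. Choose $\delta$ so small that, whenever $p\in\Gamma_\theta$ and $|p-p_0^*|\le3\delta$, we have $u(p)\in\mathcal I_u$ and $E(p)\in\mathcal I_E$, the quantities (4) stay bounded away from zero, and $J(p)$ stays in a compact subset of the $J$-projection of both boxes.

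A *probe* consists of a vector variable $p$, subject to $\mathrm{Small}(p-q_0)$, and numbers of order one with values $\hat J_1,\dots,\hat J_r,\hat u,\hat E$. Let $X^{(i)}$ be a copy of $\hat J_i$ of order $i$, and let $I$ be the constant $1$ of order one. Put
$$P_j=p+j\alpha I_1+\beta\sum_{i=1}^rj^iX_2^{(i)}\qquad(0\le j\le r).$$
Impose $[P_j]_{r+1}$ for all $j$. Using Step 4, also impose
$$\Phi(\hat J,\hat u)=0,\qquad\Psi(\hat J,\hat E)=0,\qquad\hat u\in\mathcal I_u,\qquad\hat E\in\mathcal I_E .$$

*Soundness.* We have $H(p)=O(\eta^{r+1})$. Move $p$ by $O(\eta^{r+1})$ onto $\Gamma_\theta$. This preserves the estimates $H(P_j)=O(\eta^{r+1})$. The function
$$\varphi(t)=H\Big(p+t\alpha I_1/h+\beta\sum_it^iX_2^{(i)}/h^i\Big)$$
has bounded derivatives up to order $r+1$ on $[0,rh]$. It satisfies $\varphi(jh)=O(h^{r+1})$ for $0\le j\le r$. Taylor's formula and inversion of a Vandermonde matrix give $h^i\varphi^{(i)}(0)=O(h^{r+1})$. In particular, $\varphi^{(i)}(0)=O(\eta)$ for $i\le r$.

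Let $G(x)=H(p+x_1\alpha e_1+x_2\beta e_2)$. By (10), the Taylor coefficients up to order $r$ of
$$t\mapsto G\Big(t,\sum_i\hat J_it^i\Big)$$
are also $O(\eta)$. The $i$-th coefficient is $\partial_2G(0)\hat J_i$ plus a polynomial in $\hat J_1,\dots,\hat J_{i-1}$ with bounded coefficients. It vanishes when $\hat J=J(p)$. Induction on $i$ gives $\hat J=J(p)+O(\eta)$.

The mean value theorem, applied to $\Phi$ and $\Psi$, now gives
$$\hat u=u(p)+O(\eta),\qquad\hat E=E(p)+O(\eta).$$

*Intended solution.* Take any $p\in\Gamma^*$ sufficiently near $p_0^*$, with the exact values $J(p),u(p),E(p)$. Then $H^*(P_j)=O(\eta^{r+1})$ by the definition of $J(p)$, and all constraints of the probe hold.

To impose $x_b=e^{x_a}$, use two probes, at points $p$ and $p'$, and require
$$x_a=\hat u-\hat u',\qquad\hat E=x_b\hat E' .$$
By (1), $E(p)/E(p')=e^{u(p)-u(p')}$. Since $E(p')$ is bounded away from zero, we get $x_b=e^{x_a}+O(\eta)$.

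By the last entry of (4), $u$ has nonzero derivative along some curve in $\Gamma^*$ through $p_0^*$. So in the intended solution $u(p)-u(p')$ can take every value in a fixed interval $[-\rho,\rho]$.

### Step 6: comparing $x_0$ with the error

Let $X$ represent $x_0$, and let $Y$ be the constant $1$ of order two. Put $K'=C'K$ for a large constant integer $C'$. Impose
$$\mathrm{Small}(K'U_1),\qquad H(p_0+X_1-K'Y_1)>0 .$$

The first constraint gives $\eta<\delta/K'$, which justifies our assumption that $\eta$ is small. It also gives $X_1-K'Y_1=(x_0-K'h)he_1+O(\eta^2)$, a vector of size $O(\eta)$. Hence
$$H(p_0+X_1-K'Y_1)=\frac h\lambda(x_0-K'h)+O(\eta^2).$$
If $x_0>0$, the intended solution satisfies both constraints for small $\eta$. This proves completeness.

For soundness, there is a constant $C$, independent of $C'$, such that all equations of $\Sigma$ hold with error at most $\varepsilon:=Ch$, and
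$$h\le C/K',\qquad x_0\ge(K'-C)h .$$
For large $C'$, these give $\varepsilon\le1/K$ and $x_0\ge K\varepsilon$. By (10), all values are bounded by a constant $B$.

Each variable and equation of $\Sigma$ contributes a bounded number of vector variables and inequalities. All coefficients are constants, except for $K'$. So the construction takes polynomial time. This proves Proposition 8. ∎

## 6. Proofs of the main results

### Proof of Theorem 2

It is ∃ℝ-complete to decide whether a system of equations of the forms $x=1$, $x+y=z$, $xy=1$ has a solution with all variables in $[\frac12,2]$ [1]. Express the range conditions as $x-\frac12=v^2$ and $2-x=w^2$. This gives an arithmetic system $\Sigma_0$ without exponentials, all of whose real solutions have coordinates in $[-2,2]$.

We use the following consequence of [13]. For an integer polynomial of degree at most four, a positive minimum on the cube $[-B,B]^n$ is at least $2^{-2^{\mathrm{poly}(s)}}$, where $s\geq n$ is the input size. Apply this to the sum of the squared residuals of $\Sigma_0$. We obtain a polynomially bounded $m$ such that, if $\Sigma_0$ has a $2^{-2^m}$-solution in the cube, then it has an exact solution.

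Form $\Sigma$ by adding the equations
$$o=1,\qquad t_0+t_0=o,\qquad t_{i+1}=t_i^2\quad(0\le i<m).$$
Let $t_m$ be the distinguished variable $x_0$, and apply Proposition 8 with $K=100$.

If $\Sigma_0$ is solvable, then the sign system is satisfiable by completeness.

Conversely, take the $\varepsilon$-solution given by soundness, and put $d_i=|t_i-2^{-2^i}|$. Then
$$d_0\le\varepsilon,\qquad d_{i+1}\le d_i\big(2\cdot2^{-2^i}+d_i\big)+\varepsilon .$$
Since $\varepsilon\le1/100$, induction gives $d_i\le3\varepsilon$ for all $i$. Thus
$$100\varepsilon\le t_m\le2^{-2^m}+3\varepsilon .$$
So $\varepsilon\le2^{-2^m}$, and $\Sigma_0$ is solvable. ∎

### Proof of Theorem 1(a)

Hardness follows from Theorem 2. Membership uses a standard substitution. Multiply all inputs by a common denominator, which does not affect the answer. For a hidden neuron with weights $w_i$ and bias $b$, introduce positive variables $v_i=e^{-w_i}$ and $v_0=e^{-b}$. On an integer input $x$, the neuron outputs
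$$\Big(1+v_0\prod_iv_i^{x_i}\Big)^{-1}.$$
Repeated squaring and inversion express this with polynomially many quadratic equations. So consistency is an existential sentence over the real field, of polynomial size. ∎

### Proof of Theorem 1(b)

A training instance is an existential sentence about $\mathbb R_{\exp}$. This gives one direction.

For the other, let $\mathcal E_n=\mathbb Z[x_1,\dots,x_n,e^{x_1},\dots,e^{x_n}]$. Every existential sentence can be effectively rewritten as $\exists x\,g(x)=0$, with $g\in\mathcal E_n$ for some $n$. We use two unconditional results from the work of Macintyre and Wilkie [16, 22].

* **(MW1)** There is a recursive set of true sentences which, together with the true existential sentences, axiomatizes $\mathrm{Th}(\mathbb R_{\exp})$.
* **(MW2)** If $g\in\mathcal E_n$ has a real zero, then it has a zero $a$ such that $F(a)=0$ and $\det F'(a)\ne0$ for some $F\in\mathcal E_n^{\,n}$.

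It suffices to enumerate, using a training oracle, all $g$ that have a real zero. By (MW1), the theory is then recursively enumerable relative to the oracle. Being complete, it is decidable relative to the oracle.

*Certificates.* Use the maximum norm. A *certificate* consists of $F\in\mathcal E_n^{\,n}$, a closed rational cube $Q$ with centre $c$ and radius $t>0$, and an invertible rational matrix $A$, such that
$$\max_{x\in Q}\|\mathrm{Id}-AF'(x)\|<\tfrac12,\qquad|AF(c)|<t/2 .$$
These are strict inequalities between computable reals, so certificates can be enumerated. For a certificate, $x\mapsto x-AF(x)$ is a contraction of $Q$. Thus $F$ has a unique zero $a\in Q$, and
$$|x-a|\le2\|A\|\,|F(x)|\qquad(x\in Q). \tag{11}$$
Every nonsingular zero has a certificate. By (MW2), it remains to decide with the oracle whether $g(a)=0$, given $g$ and a certificate for $a$.

*The arithmetic system.* Choose an integer $m$ with $|x_i|/m\le\rho$ on $Q$. Break the conditions
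$$F(x)=0,\qquad(x_i-c_i)^2+w_i^2=t^2\quad(1\le i\le n),$$
and the computation of $g(x)^2$, into single operations. Compute $e^{x_i}$ as $(e^{x_i/m})^m$.

Let $\Lambda$ be an integer bounding all constants and intermediate values for $x\in Q$ and $|w_i|\le t$. Store each value $v$ as $v/\Lambda$. A product $v_1v_2=v_3$ then becomes
$$(v_1/\Lambda)(v_2/\Lambda)=(1/\Lambda)(v_3/\Lambda).$$
Also store $x_i/m$ and $e^{x_i/m}$ unscaled; they lie in $[-2,2]$. Rational constants in $[-1,1]$ can be defined by additions without leaving that interval.

This gives an arithmetic system $\Sigma$ with distinguished variable $x_0=g(x)^2/\Lambda$. The point $a$ gives a solution that meets the range conditions of Proposition 8.

*Error propagation.* All operations have computable Lipschitz constants on bounded sets. So we can compute $C_1$ such that every $\varepsilon$-solution with coordinates in $[-B,B]$ and $\varepsilon\le1$ yields a point $x$ with
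$$\operatorname{dist}(x,Q)\le C_1\varepsilon,\qquad|F(x)|\le C_1\varepsilon,\qquad|x_0-g(x)^2/\Lambda|\le C_1\varepsilon .$$
Projecting $x$ onto $Q$ and applying (11), we can compute $C_2$ such that
$$x_0\le g(a)^2/\Lambda+C_2\varepsilon .$$

Apply Proposition 8 with an integer $K>C_2$. If $g(a)\neq0$, the sign system is satisfiable by completeness. If $g(a)=0$, it is unsatisfiable, since soundness would give $K\varepsilon\le x_0\le C_2\varepsilon$. One oracle query therefore decides whether $g(a)=0$. ∎

### Proof of Corollary 3

Statements 1 and 2 are equivalent by Theorem 1(b).

Statement 1 implies 3 by binary search. For 3 ⇒ 2, use the targets $t_i=(1+y_i)/2$. If a consistent network exists, scaling its output shows that the infimum is $0$. Otherwise every network has some point with $y_if(x_i)\le0$, so the infimum is at least $1/4$.

For 2 ⇒ 4, list the finitely many positive instances of size $s$. For each, search for rational parameters with $yf(x)>1$ on the sample, and let $W(s)$ bound all parameters found. For 4 ⇒ 2, maximize $\min_iy_if(x_i)$ over the compact parameter box, to within $1/3$. The maximum is at least $1$ on positive instances and at most $0$ on negative ones. ∎

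The gap between $0$ and $1/4$ also applies to the training problem in the format of [11]. Take the five-node fully connected network, with every neuron logistic, every parameter active, squared error and threshold $1/5$. This problem is Turing equivalent to $\mathrm{Th}(\mathbb R_{\exp})$.

## References

1. M. Abrahamsen, A. Adamaszek, T. Miltzow. The art gallery problem is ∃ℝ-complete. *J. ACM* 69 (2022).
2. M. Abrahamsen, L. Kleist, T. Miltzow. Training neural networks is ∃ℝ-complete. *NeurIPS* 2021.
3. J. Ax. On Schanuel's conjectures. *Ann. of Math.* 93 (1971), 252–268.
4. A. Berarducci, F. Gallinaro. On the elementary theory of the real exponential field. arXiv:2603.08365 (2026).
5. D. Bertschinger, C. Hertrich, P. Jungeblut, T. Miltzow, S. Weber. Training fully connected neural networks is ∃ℝ-complete. *NeurIPS* 2023.
6. A. Blum, R. Rivest. Training a 3-node neural network is NP-complete. *NIPS* 1988.
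7. B. DasGupta, H. Siegelmann, E. Sontag. On the complexity of training neural networks with continuous activation functions. *IEEE Trans. Neural Networks* 6 (1995).
8. L. van den Dries. *Tame Topology and O-minimal Structures.* Cambridge University Press, 1998.
9. C. Fefferman. Reconstructing a neural net from its output. *Rev. Mat. Iberoamericana* 10 (1994).
10. B. Hammer. Training a sigmoidal network is difficult. *ESANN* 1998.
11. T. Hankala, M. Hannula, J. Kontinen, J. Virtema. Complexity of neural network training and ETR: extensions with effectively continuous functions. arXiv:2305.11833 (2023).
12. O. Isac, Y. Zohar, C. Barrett, G. Katz. DNN verification, reachability, and the exponential function problem. *CONCUR* 2023.
13. G. Jeronimo, D. Perrucci, E. Tsigaridas. On the minimum of a polynomial function on a basic closed semialgebraic set and applications. *SIAM J. Optim.* 23 (2013).
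14. L. K. Jones. The computational intractability of training sigmoidal neural networks. *IEEE Trans. Inform. Theory* 43 (1997).
15. A. Macintyre, E. Sontag. Finiteness results for sigmoidal "neural" networks. *STOC* 1993.
16. A. Macintyre, A. J. Wilkie. On the decidability of the real exponential field. In *Kreiseliana*, A K Peters, 1996, 441–467.
17. T. Miltzow, R. Schmiermann. On classifying continuous constraint satisfaction problems. *TheoretiCS* (2024), article 10.
18. M. Schaefer, D. Štefankovič. Fixed points, Nash equilibria, and the existential theory of the reals. *Theory Comput. Syst.* 60 (2017).
19. J. Šíma. Back-propagation is not efficient. *Neural Networks* 9 (1996).
20. J. Šíma. Training a single sigmoidal neuron is hard. *Neural Computation* 14 (2002).
21. V. Vlačić, H. Bölcskei. Affine symmetries and neural network identifiability. arXiv:2006.11727 (2020).
22. A. J. Wilkie. Model completeness results for expansions of the ordered field of real numbers by restricted Pfaffian functions and the exponential function. *J. Amer. Math. Soc.* 9 (1996), 1051–1094.
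23. A. J. Wilkie. A theorem of the complement and some new o-minimal structures. *Selecta Math.* 5 (1999).
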